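\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Gibbons rigidity]{Gibbons Rigidity for Harmonic Maps and Yang--Mills Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Gibbons conjecture for harmonic maps into the two-sphere, in every dimension and every degree. If an entire harmonic map with bounded gradient stays in a compact subset of an open hemisphere outside a cylinder around a codimension-two plane, then it is a rational function of the normal variable or of its conjugate. No stability, minimising or smallness assumption is made. The proof couples a cylindrical monotonicity formula with the identity for transverse dilations. The resulting inequality tolerates the logarithmic divergence of the second moment of a harmonic sphere. Under decay hypotheses, the same argument gives rigidity for arbitrary targets in dimensions three and four, for Yang--Mills connections with any compact structure group in dimensions five and six, and for $G_2$-instantons of any charge. As an application, we obtain $C^1$ convergence of the level sets of harmonic maps which bubble with degree one at a single scale.
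\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns entire harmonic maps whose energy is concentrated around a plane of codimension two, and Yang--Mills connections concentrated around a plane of codimension four. The question is whether such solutions can vary along the plane. For a closed submanifold $N\subset\R^L$, harmonic maps $u:\R^m\times\R^2\to N$ are the critical points of
\begin{equation*}
E(u)=\frac12\int|\nabla u|^2.
\end{equation*}
We write $x=(y,z)\in\R^m\times\R^2$ with $m\geq1$. All maps and connections are smooth.

The model for this question is the Gibbons conjecture for the Allen--Cahn equation $\Delta v=v^3-v$. It asserts that a bounded entire solution which tends to $\pm1$ as $x_n\to\pm\infty$, uniformly in the other variables, depends only on $x_n$. It was proved in all dimensions by Barlow--Bass--Gui \cite{BBG}, Berestycki--Hamel--Monneau \cite{BHM} and Farina \cite{Farina}. Their arguments rely on the scalar nature of the equation.

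In codimension two the answer depends on the model. For the complex Ginzburg--Landau equation, D\'avila--del Pino--Medina--Rodiac \cite{DPMR} found helical vortex filaments which stay in a cylinder and are not two-dimensional. For the self-dual Abelian Higgs model, De Philippis--Halavati--Pigati \cite{DHP} formulated a Gibbons conjecture at unit density. They proved it in dimension at most four, and for local minimisers in general. Nguyen--Wang \cite{NW} settled the remaining cases by means of a cylindrical monotonicity formula.

For harmonic maps, the basic question is whether a solution that looks like a family of harmonic spheres over a plane must be a constant family. Blow-ups which are constant along the concentration set can be found at \emph{almost every} point of that set, by work of Lin \cite{Lin} and Lin--Rivi\`ere \cite{LR}; Tian \cite{Tian} treats Yang--Mills connections. These results say nothing about a given entire solution. The classical Liouville theorems, on the other hand, concern maps which carry no bubble. Hildebrandt--Jost--Widman \cite{HJW} showed that an entire harmonic map into a regular ball is constant, and Jost--Xin--Yang \cite{JXY} allowed larger subsets of spheres. In dimension at least three, Jin \cite{Jin} obtained constancy when the map has a limit at infinity, and Zhang \cite{Zhang} when it takes values in a strictly convex ball outside a \emph{compact} set. If the compact set is replaced by a cylinder, nonconstant solutions appear. To our knowledge their classification was not known in any dimension $m+2\geq3$, even in degree one.

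Two features distinguish this problem from those above. First, the planar problem is conformally invariant. Its solutions of degree $d$ form a noncompact family of dimension $4|d|+2$, and the sizes of the bubbles can vary with $y$ as well as their positions. Second, the energy density of a harmonic sphere generally decays only like $|z|^{-4}$, so its second moment diverges. The excess decay theory of \cite{DHP}, which uses a vortex of fixed size with exponential tails, is therefore not available.

Our main hypothesis, for maps into a unit sphere, is that for some point $p$ of the sphere and some $c,R_0>0$,
\begin{equation}\label{hemisphere}
u(y,z)\cdot p\geq c\qquad\text{whenever }|z|\geq R_0.
\end{equation}

\begin{theorem}[Gibbons rigidity]\label{Main}
Let $u:\R^m\times\R^2\to S^2$ be a harmonic map with bounded gradient which satisfies \eqref{hemisphere}. Then $u(y,z)=u_0(z)$, where $u_0$ is a rational function of $z$ or of $\bar z$.
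\end{theorem}

In particular, the statement holds in the form originally proposed by Gibbons for domain walls.

\begin{corollary}
A harmonic map $u:\R^m\times\R^2\to S^2$ with bounded gradient, which converges to a point as $|z|\to\infty$ uniformly in $y$, does not depend on $y$.
\end{corollary}

The gradient bound can be replaced by a condition on the density at infinity,
\begin{equation}\label{density}
\Theta(u)=\lim_{r\to\infty}\frac1{|B^m_r|}\int_{B_r^{m+2}}\frac12|\nabla u|^2,
\end{equation}
and the result then extends to other targets. Under the hypotheses of the next theorem, the maps $u(y,\cdot)$ extend continuously to $S^2=\R^2\cup\{\infty\}$ and lie in one free homotopy class. We denote by $\mathcal E(u)$ the infimum of the energy among continuous $W^{1,2}$ maps in this class.

\begin{theorem}\label{General}
Let $u:\R^m\times\R^2\to N$ be a harmonic map with $\Theta(u)<\infty$. Assume that either $N$ is a round sphere and \eqref{hemisphere} holds, or $N$ is arbitrary and $|\nabla u|\leq C|z|^{-2}$ for $|z|\geq R_0$. If $m\leq2$, or if $\Theta(u)=\mathcal E(u)$, then $u$ does not depend on $y$.
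\end{theorem}

The cylinder in Theorem \ref{General} cannot be widened to a region $\{|z|\leq C(1+|y|)^\alpha\}$ for any $\alpha>0$. Indeed, for $y,z\in\mathbb C$ and $d\geq2$, the holomorphic map $(z^d-y)^{-1}$ from $\mathbb C^2$ to $\mathbb C\cup\{\infty\}$ has finite density and is not two-dimensional. Its modulus is at most $1/2$ on $\{|z|^d\geq|y|+2\}$.

Only the stress-energy tensor enters the central part of the proof, so we also obtain a result in gauge theory. Here $z\in\R^4$.

\begin{theorem}\label{YM}
Let $A$ be a Yang--Mills connection on $\R^m\times\R^4$ with compact structure group and bounded curvature $F$. Assume one of the following.
\begin{enumerate}
\item $m=1$, and $|z|^2|F|\to0$ as $|z|\to\infty$, uniformly in $y$.
\item $m=2$, and $|F|\leq C|z|^{-3}$.
\item $m=3$, $|F|\leq C|z|^{-3}$, $A$ is a $G_2$-instanton, and $\R^3\times\{0\}$ is associative.
\end{enumerate}
Then, up to gauge, $A$ is the pullback of a finite-energy Yang--Mills connection on $\R^4$. In case \textup{(3)} this connection is anti-self-dual.
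\end{theorem}

A linearised form of (3) is the Liouville theorem in the appendix of Walpuski \cite{Walpuski}, and Y.~Wang \cite{Wang} studied dimensional reduction of instantons on products with a circle. We do not settle the problem for general Yang--Mills connections when $m\geq3$.

By compactness, Theorem \ref{Main} describes single-scale bubbling at \emph{every} point.

\begin{theorem}\label{Levels}
Let $\Sigma$ be a properly embedded codimension-two submanifold of a Riemannian manifold $M$, and let $K\subset\Sigma$ be compact. Suppose that $\varepsilon_i\to0$, and that $u_i:M\to S^2$ are harmonic maps with
\[
\varepsilon_i|\nabla u_i|\leq\Lambda\ \text{ on }M,\qquad u_i\cdot p\geq c>0\ \text{ on }\{\operatorname{dist}(\cdot,\Sigma)\geq\Lambda\varepsilon_i\}.
\]
Then every blow-up at scale $\varepsilon_i$ with centres in $K$ is a rational function of the normal variable or of its conjugate. Suppose also that $u_i$ has degree $\pm1$ over $-p$ on the normal discs of radius $\Lambda\varepsilon_i$. Then, for large $i$, the level sets $\{u_i=q\}$ with $q\cdot p\leq0$ are normal graphs over $K$. These graphs tend to zero in $C^1$, uniformly in $q$.
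\end{theorem}

Let us describe the proof. Let $\mathbf D(r)$ be $r^{2-m}$ times the energy in $B^m_r\times\R^2$ in excess of the topological lower bound. As in \cite{NW}, dilations in $y$ show that $\mathbf D$ is nondecreasing. In \cite{NW} one then proves $\mathbf D(r)\to0$ from the excess decay of \cite{DHP}. We use dilations in $z$ instead. By conformal invariance, these detect exactly the energy $|\nabla_yu|^2$. They bound it by its \emph{radial} part multiplied by the second moment of the energy, and the radial part is what makes $\mathbf D$ increase. The second moment grows logarithmically. If $\mathbf D\not\equiv0$, we arrive for large $r$ at
\[
\mathbf D(2r)-\mathbf D(r)\geq\kappa\,\frac{\mathbf D(r)^2}{\log r},\qquad\mathbf D(r)\leq C\log r.
\]
These inequalities contradict the divergence of the harmonic series, in the manner of Karp's Liouville theorem \cite{Karp}. The argument would fail with any higher power of the logarithm, so we need the exact decay $|\nabla u|\leq C|z|^{-2}$. We derive it from \eqref{hemisphere} using the conservation laws of sphere-valued maps.

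Section \ref{Prelim} fixes the notation. Section \ref{Excess} proves the vanishing theorem for stress-energy tensors, and Section \ref{Decay} establishes the sharp decay. Theorems \ref{Main}, \ref{General} and \ref{Levels} are proved in Section \ref{Harmonic}, and Theorem \ref{YM} in Section \ref{Gauge}. The appendix contains a linear estimate.

\section{Preliminaries and notations}\label{Prelim}

We work on $\R^n=\R^m\times\R^k$. Indices $i,j$ refer to $y$, indices $\alpha,\beta$ to $z$, and $a,b,c$ to all coordinates. We write $B_r=B_r^m(0)$ and $\nu=y/|y|$. Constants $C$ may depend on the solution, but not on points or radii.

\subsection{Stress-energy tensors}
For a harmonic map, put
\[
k=2,\qquad e=\tfrac12|\nabla u|^2,\qquad P_{ab}=\partial_au\cdot\partial_bu.
\]
For a Yang--Mills connection, fix an invariant inner product on the Lie algebra and put
\[
k=4,\qquad e=\tfrac12|F|^2=\tfrac12\sum_{a<b}|F_{ab}|^2,\qquad P_{ab}=\sum_c\langle F_{ac},F_{bc}\rangle.
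\]
In both cases $P$ is a smooth field of symmetric matrices, and
\begin{equation}\label{stress}
P\geq0,\qquad\tr P=ke,\qquad\dv S=0\quad\text{for }S=eI-P.
\end{equation}
For harmonic maps, the last identity implies the usual monotonicity of $r^{-m}\int_{B_r^n(x)}e$. Hence the limit \eqref{density} exists in $[0,\infty]$, and
\begin{equation}\label{ballmono}
\int_{B_1^n(x)}e\leq|B_1^m|\,\Theta(u)\qquad\text{for all }x.
\end{equation}

\subsection{Two-dimensional solutions}\label{Planar}
A continuous $W^{1,2}$ map $S^2\to S^2$ of degree $d$ has energy at least $4\pi|d|$. A finite-energy harmonic map $\R^2\to S^2$ extends smoothly to $S^2$ \cite{SU}. It is a rational function of $z$ or $\bar z$ \cite{EW}, so its energy equals $4\pi|d|$.

\subsection{Excess quantities}
Let $\sigma\in[0,1)$. A smooth field $P$ satisfying \eqref{stress} is called \emph{$\sigma$-confined} if there are $\Lambda$ and $R_0\geq2$ such that
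\begin{equation}\label{confined}
\sup_y\int_{B_1(y)\times B_{R_0}^k}e\leq\Lambda,\qquad e\leq\Lambda|z|^{\sigma-k-2}\ \text{ for }|z|\geq R_0.
\end{equation}
Define the tilt density $t=\sum_iP_{ii}$ and the fibre integrals
\[
\mathbf K_{ij}(y)=\int_{\R^k}P_{ij}\,dz,\qquad\mathbf t=\tr\mathbf K,\qquad\mathbf f(y)=\int_{\R^k}\Bigl(e-\frac t2\Bigr)dz.
\]
These are continuous by dominated convergence. For a harmonic map, $t=|\nabla_yu|^2$ and $\mathbf f(y)$ is the energy of $u(y,\cdot)$. The tilt excess and its radial part are
\[
\mathbf T(r)=r^{2-m}\int_{B_r}\mathbf t,\qquad\mathbf N(r)=r^{2-m}\int_{B_{2r}\setminus B_r}\mathbf K_{\nu\nu}.
\]
Put $\mu(R)=\log R$ if $\sigma=0$, and $\mu(R)=R^\sigma$ otherwise. For $r,R\geq R_0$, \eqref{confined} gives $\mathbf T(r)\leq Cr^2$ and
\begin{equation}\label{moments}
\int_{|z|>R}e\,dz\leq CR^{\sigma-2},\qquad\int_{B_{2r}}\int_{|z|<2R}|z|^2e\leq Cr^m\mu(R).
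\end{equation}
Finally, fix a smooth $\chi:\R\to[0,1]$ equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$, and set $\chi_R(z)=\chi(|z|/R)$.

\section{Excess vanishing}\label{Excess}

In this section $P$ is an arbitrary $\sigma$-confined field.

\begin{theorem}\label{Abstract}
We have $t\equiv0$ in each of the following cases.
\begin{enumerate}
\item $m=1$.
\item $m=2$ and $\sigma=0$.
\item $m\geq3$, $\sigma=0$, and there is a constant $E_0$ such that
\begin{equation}\label{minimal}
\mathbf f\geq E_0\quad\text{on }\R^m,\qquad\lim_{r\to\infty}r^{-m}\int_{B_r}(\mathbf f-E_0)=0.
\end{equation}
\end{enumerate}
\end{theorem}

We begin with a localised identity of Derrick--Pohozaev type.

\begin{lemma}[Transverse dilations]\label{Dilation}
For $r\geq R_0$ we have $\mathbf T(r)\leq C\mu(r)$. If $\sigma=0$, then also
\begin{equation}\label{reverse}
\mathbf T(r)\leq C\bigl(\mathbf N(r)\log r\bigr)^{1/2}+Cr^{-2}.
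\end{equation}
\end{lemma}

\begin{proof}
By \eqref{stress},
\[
\sum_\alpha S_{\alpha\alpha}=ke-\sum_\alpha P_{\alpha\alpha}=t.
\]
Let $R\geq R_0$ and $X=\chi_R(z)z$. Then $\dv(SX)=\chi_Rt+O(e)$, where the error is supported in $\{R\leq|z|\leq2R\}$. Also $S(\nu,X)=-\chi_RP(\nu,z)$, since $\nu\perp z$. Integrate over $B_s\times\R^k$ and use the first bound in \eqref{moments}, both for the error and for $(1-\chi_R)t$. This gives
\[
\int_{B_s}\mathbf t\leq\int_{\partial B_s}\int_{|z|<2R}|P(\nu,z)|+Cs^mR^{\sigma-2}.
\]
Since $P\geq0$, we have $|P(\nu,z)|^2\leq P(\nu,\nu)\,k|z|^2e$. Average over $s\in[r,2r]$, and apply the Cauchy--Schwarz inequality and the second bound in \eqref{moments}:
\[
\int_{B_r}\mathbf t\leq\frac Cr\Bigl(\int_{B_{2r}\setminus B_r}\mathbf K_{\nu\nu}\Bigr)^{1/2}\bigl(r^m\mu(R)\bigr)^{1/2}+Cr^mR^{\sigma-2}.
\]
Equivalently,
\begin{equation}\label{twoscale}
\mathbf T(r)\leq C\bigl(\mathbf N(r)\mu(R)\bigr)^{1/2}+Cr^2R^{\sigma-2}.
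\end{equation}
For $\sigma=0$, the choice $R=r^2$ gives \eqref{reverse}.

For any $\sigma$, take $R=r$ in \eqref{twoscale}. Since $\mathbf N(r)\leq2^{m-2}\mathbf T(2r)$, Young's inequality gives
\[
\mathbf T(r)\leq\tfrac18\mathbf T(2r)+C\mu(r).
\]
We iterate this. As $8^{-l}\mathbf T(2^lr)\leq C2^{-l}r^2\to0$, we obtain
\[
\mathbf T(r)\leq C\sum_{l\geq0}8^{-l}\mu(2^lr)\leq C\mu(r).\qedhere
\]
\end{proof}

The next lemma adapts the cylindrical monotonicity formula of Nguyen--Wang, together with their integration from infinity \cite[Section 3]{NW}. The inequality $\mathbf f\geq E_0$ takes the place of their improved Modica inequality.

\begin{lemma}[Cylindrical monotonicity]\label{Monotonicity}
Assume $\sigma=0$ and \eqref{minimal}. Put
\[
\mathbf B(r)=r^{2-m}\int_{B_r}(\mathbf f-E_0),\qquad\mathbf D=\mathbf B+\tfrac12\mathbf T.
\]
Then $\mathbf D$ is nondecreasing, and for $r\geq R_0$,
\begin{equation}\label{increment}
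\mathbf N(r)+\mathbf B(r)\leq C\bigl(\mathbf D(2r)-\mathbf D(r)\bigr),\qquad\mathbf D(r)\leq C\log r.
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathbf q=\mathbf f-E_0+\mathbf t/2=\int_{\R^k}e\,dz-E_0$, and
\[
M_{ij}=\mathbf q\,\delta_{ij}-\mathbf K_{ij}=\int_{\R^k}S_{ij}\,dz-E_0\delta_{ij}.
\]
Test $\dv S=0$ with $\chi_R(z)\varphi(y)$, where $\varphi\in C_c^\infty(\R^m;\R^m)$. The term containing $\nabla\chi_R$ is $O(R^{-3})$ by \eqref{moments}. Hence $M$ is divergence-free in distributions.

Since $M$ is continuous, testing with radial vector fields gives
\[
\int_{B_r}\tr M=r\int_{\partial B_r}M_{\nu\nu}\qquad\text{for every }r>0.
\]
With $\mathbf Q(r)=\int_{B_r}\mathbf q$, this reads
\[
m\mathbf Q(r)-\int_{B_r}\mathbf t=r\mathbf Q'(r)-r\int_{\partial B_r}\mathbf K_{\nu\nu}.
\]
As $\mathbf D=r^{2-m}\mathbf Q$, we conclude that
\begin{equation}\label{monoformula}
r\mathbf D'(r)=r^{3-m}\int_{\partial B_r}\mathbf K_{\nu\nu}+2\mathbf B(r).
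\end{equation}
Both terms on the right are nonnegative, and $\mathbf B(s)\geq C^{-1}\mathbf B(r)$ for $r\leq s\leq2r$. Integrating \eqref{monoformula} over $[r,2r]$ proves the first inequality in \eqref{increment}.

Formula \eqref{monoformula} also gives $r\mathbf D'\geq2\mathbf D-\mathbf T$, that is,
\[
(r^{-2}\mathbf D)'\geq-r^{-3}\mathbf T.
\]
By \eqref{minimal} and Lemma \ref{Dilation}, $r^{-2}\mathbf D(r)\to0$. Therefore
\[
\mathbf D(r)\leq r^2\int_r^\infty s^{-3}\mathbf T(s)\,ds\leq C\log r.\qedhere
\]
\end{proof}

\begin{lemma}\label{Sequence}
Let $(D_j)$ be a nonnegative nondecreasing sequence, and put $\Delta_j=D_{j+1}-D_j$. Suppose that, for all large $j$,
\[
D_j\leq Cj,\qquad D_j\leq C\bigl(\Delta_j+(j\Delta_j)^{1/2}+4^{-j}\bigr).
\]
Then $D_j=0$ for all $j$.
\end{lemma}

\begin{proof}
Otherwise $D_j$ is eventually bounded below by a positive constant, and the term $4^{-j}$ can be absorbed. For large $j$, it follows that $\Delta_j$ is at least a fixed multiple of $\min\{D_j,D_j^2/j\}$. Since $D_j\leq Cj$, we get $\Delta_j\geq\kappa D_j^2/j$ for some $\kappa>0$. Hence
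\[
\frac1{D_j}-\frac1{D_{j+1}}\geq\frac1{D_j}-\frac1{D_j+\kappa D_j^2/j}=\frac\kappa{j+\kappa D_j}\geq\frac\kappa{(1+\kappa C)j}.
\]
The left side is summable in $j$ and the right side is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Abstract}]
If $m=1$, Lemma \ref{Dilation} gives $\int_{B_r}\mathbf t\leq C\mu(r)/r\to0$. Thus $t\equiv0$.

If $m=2$, then $\mathbf T(r)=\int_{B_r}\mathbf t$ is nondecreasing and $\mathbf N(r)\leq\mathbf T(2r)-\mathbf T(r)$. By Lemma \ref{Dilation}, the sequence $D_j=\mathbf T(2^j)$ satisfies the hypotheses of Lemma \ref{Sequence}. Hence $\mathbf T\equiv0$.

In case (3), let $D_j=\mathbf D(2^j)$. By \eqref{reverse} and \eqref{increment}, for large $j$ we have $D_j\leq Cj$ and
\[
D_j=\mathbf B(2^j)+\tfrac12\mathbf T(2^j)\leq C\Delta_j+C(j\Delta_j)^{1/2}+C4^{-j}.
\]
Lemma \ref{Sequence} gives $\mathbf D\equiv0$, and again $t\equiv0$.
\end{proof}

\section{Decay away from the cylinder}\label{Decay}

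We now show that the qualitative hypothesis \eqref{hemisphere} forces the decay rate of a planar harmonic sphere.

\begin{proposition}\label{SharpDecay}
Let $u:\R^m\times\R^2\to S^\ell$ be a harmonic map which satisfies \eqref{hemisphere} and
\begin{equation}\label{uloc}
\sup_x\int_{B_1^n(x)}|\nabla u|^2<\infty.
\end{equation}
Then there are $p_\infty\in S^\ell$ and $C,R_1>0$ such that
\[
|u-p_\infty|\leq C|z|^{-1},\qquad|\nabla u|\leq C|z|^{-2}\qquad\text{for }|z|\geq R_1.
\]
\end{proposition}

\begin{proof}
Since $\Delta u=-|\nabla u|^2u$, we have the standard conservation laws
\begin{equation}\label{Noether}
\dv J_{\eta,\xi}=0,\qquad J_{\eta,\xi}=(u\cdot\eta)\nabla(u\cdot\xi)-(u\cdot\xi)\nabla(u\cdot\eta),
\end{equation}
for all $\eta,\xi\in\R^{\ell+1}$. On $\{|z|\geq R_0\}$ define the bounded map
\[
W=\frac u{u\cdot p}-p\in p^\perp.
\]
For $\xi\perp p$, we have there
\begin{equation}\label{gnomonic}
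J_{p,\xi}=(u\cdot p)^2\,\nabla(W\cdot\xi),\qquad(u\cdot p)^2=(1+|W|^2)^{-1}.
\end{equation}
For $\beta>0$, let $(\mathrm H_\beta)$ be the statement that $|u-p_\infty|\leq C|z|^{-\beta}$ for all large $|z|$.

\medskip\noindent\textbf{Claim 1.} There are $p_\infty$ and $\theta>0$ for which $(\mathrm H_\theta)$ holds.

\begin{proof}[Proof of Claim 1]
Fix $\xi\perp p$. Put
\[
w=(1-\chi_{2R_0})\,W\cdot\xi,\qquad a=\max\{u\cdot p,c\}^2,\qquad G=a\nabla w-J_{p,\xi},
\]
with $w$ extended by zero. Then $w$ is smooth and bounded, $c^2\leq a\leq1$, and $|G|\leq C(1+|\nabla u|)$. By \eqref{gnomonic}, $G$ vanishes for $|z|\geq4R_0$. By \eqref{Noether}, $\dv(a\nabla w)=\dv G$ in $\R^n$.

In view of \eqref{uloc}, Lemma \ref{Linear} applies. Letting $\xi$ run over a basis of $p^\perp$, we obtain $|W-W_\infty|\leq C|z|^{-\theta}$ for a constant vector $W_\infty$. Since $u=(p+W)/|p+W|$, the claim follows.
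\end{proof}

\noindent\textbf{Claim 2.} If $(\mathrm H_\beta)$ holds, then $|\nabla u|\leq C|z|^{-1-\beta}$ for large $|z|$.

\begin{proof}[Proof of Claim 2]
Let $x=(y,z)$ with $|z|\geq2R_0$, and rescale $B^n_{|z|/2}(x)$ to the unit ball. By \eqref{Noether} and \eqref{gnomonic}, each component of $W-W_\infty$ solves a scalar equation in divergence form with coefficient $(1+|W|^2)^{-1}\in[c^2,1]$. De Giorgi's estimate bounds $W$, and hence this coefficient, in a H\"older norm on the half ball, independently of $x$. The Schauder estimate \cite[Theorem 8.32]{GT} now gives
\[
|z|\,|\nabla W(x)|\leq C\sup_{B^n_{|z|/2}(x)}|W-W_\infty|\leq C|z|^{-\beta}.\qedhere
\]
\end{proof}

\noindent\textbf{Claim 3.} If $(\mathrm H_\beta)$ holds and $3\beta\neq1$, then $(\mathrm H_{\min\{3\beta,1\}})$ holds.

\begin{proof}[Proof of Claim 3]
Let $\xi\perp p_\infty$ be a unit vector. By \eqref{Noether},
\[
\Delta(u\cdot\xi)=\dv G,\qquad G=(1-u\cdot p_\infty)\nabla(u\cdot\xi)+(u\cdot\xi)\nabla(u\cdot p_\infty).
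\]
We have
\[
1-u\cdot p_\infty=\tfrac12|u-p_\infty|^2,\qquad|u\cdot\xi|\leq|u-p_\infty|,\qquad\nabla(u\cdot p_\infty)=(p_\infty-u)\cdot\nabla u.
\]
Hence $|G|\leq2|u-p_\infty|^2|\nabla u|$. By Claim 2, $|G|\leq C|z|^{-1-3\beta}$ for $|z|\geq R$, once $R$ is large.

Let $\Gamma_0$ be the fundamental solution of $\Delta$, so that $|\nabla\Gamma_0(x)|\leq C|x|^{-m-1}$. Put $v=\sum_a\partial_a\Gamma_0*G_a$, and split the convolution into two parts.

The contribution of $\{|z'|<R\}$ is estimated by summing over unit cubes in $y'$ and using \eqref{uloc}. It has uniformly bounded $L^1$ norm on unit balls, and it is at most $C|z|^{-1}$ for $|z|\geq2R$. In the contribution of $\{|z'|\geq R\}$ we first integrate in $y'$. This bounds it by
\[
C\int_{|z'|\geq R}\frac{dz'}{|z-z'|\,|z'|^{1+3\beta}}\leq C(1+|z|)^{-\min\{3\beta,1\}}.
\]

Thus $u\cdot\xi-v$ is an entire harmonic function with bounded averages on unit balls, so it is constant. It tends to zero as $|z|\to\infty$, and therefore $u\cdot\xi=v$. For large $|z|$, the distance $|u-p_\infty|$ is comparable to the length of the projection of $u$ onto $p_\infty^\perp$. This proves the claim.
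\end{proof}

Decrease $\theta$ so that $3^l\theta\neq1$ for every integer $l\geq0$. Finitely many applications of Claim 3 give $(\mathrm H_1)$, and Claim 2 completes the proof.
\end{proof}

\section{Rigidity of harmonic maps and regularity of level sets}\label{Harmonic}

\subsection{Entire harmonic maps}

\begin{proof}[Proof of Theorem \ref{General}]
By \eqref{ballmono}, condition \eqref{uloc} holds. By assumption or by Proposition \ref{SharpDecay}, $|\nabla u|\leq C|z|^{-2}$ for large $|z|$. So $P$ is $0$-confined. For $m\leq2$, Theorem \ref{Abstract} gives $\nabla_yu=0$.

Let $m\geq3$. The gradient decay shows that $u$ has a limit along each ray in $z$, with error $O(|z|^{-1})$. It also shows that this limit depends neither on the ray nor on $y$. Hence the maps $u(y,\cdot)$ extend continuously to $S^2$ and are mutually homotopic. By the definition of $\mathcal E(u)$, we have $\mathbf f\geq\mathcal E(u)$.

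For large $r$, the set $(B_r\times\R^2)\setminus B^n_r$ is contained in
\[
(B_r\times\{|z|>\sqrt r\})\cup\bigl((B_r\setminus B_{r-1})\times\R^2\bigr).
\]
By \eqref{confined} and \eqref{moments}, its energy is $O(r^{m-1})$. Consequently,
\[
\limsup_{r\to\infty}\frac1{|B_r|}\int_{B_r}\mathbf f\leq\lim_{r\to\infty}\frac1{|B_r|}\int_{B_r\times\R^2}e=\Theta(u).
\]
If $\Theta(u)=\mathcal E(u)$, then \eqref{minimal} holds with $E_0=\mathcal E(u)$. Theorem \ref{Abstract} again gives $\nabla_yu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The gradient bound implies \eqref{uloc}. By Proposition \ref{SharpDecay},
\begin{equation}\label{dominated}
|\nabla u|\leq C(1+|z|)^{-2}\qquad\text{on }\R^n.
\end{equation}
Thus $P$ is $0$-confined and $\mathbf f$ is bounded. All the maps $u(y,\cdot)$ have the same degree $d$, so $\mathbf f\geq E_0:=4\pi|d|$. We verify the second condition in \eqref{minimal}.

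\begin{claim}
For every $\eta>0$ there is $\kappa>0$ such that $\int_{B_1(y)}\mathbf t<\kappa$ implies $\mathbf f(y)<E_0+\eta$.
\end{claim}

\begin{proof}[Proof of Claim]
Otherwise there are points $y_l$ with $\int_{B_1(y_l)}\mathbf t\to0$ and $\mathbf f(y_l)\geq E_0+\eta$. By \eqref{dominated} and elliptic regularity, a subsequence of the translates $u(y_l+\cdot,\cdot)$ converges smoothly on compact sets to a harmonic map $v$. We have $\nabla_yv=0$ on $B_1\times\R^2$, so $v(0,\cdot)$ is harmonic on $\R^2$.

By \eqref{dominated} and dominated convergence, the energies and the Jacobian integrals of $u(y_l,\cdot)$ converge to those of $v(0,\cdot)$. Hence $v(0,\cdot)$ has degree $d$ and finite energy at least $4\pi|d|+\eta$. This contradicts Section \ref{Planar}.
\end{proof}

By Chebyshev's inequality and Lemma \ref{Dilation},
\[
\Bigl|\Bigl\{y\in B_r:\int_{B_1(y)}\mathbf t\geq\kappa\Bigr\}\Bigr|\leq\frac C\kappa\int_{B_{r+1}}\mathbf t\leq\frac C\kappa\,r^{m-2}\log r.
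\]
Since $\mathbf f$ is bounded, the claim gives
\[
\limsup_{r\to\infty}\frac1{|B_r|}\int_{B_r}(\mathbf f-E_0)\leq\eta.
\]
As $\eta$ is arbitrary, \eqref{minimal} holds. Theorem \ref{Abstract} yields $u(y,z)=u_0(z)$. The map $u_0$ is harmonic and has finite energy, so it is rational in $z$ or $\bar z$.
\end{proof}

\subsection{Proof of Theorem \ref{Levels}}
Let $y_i\in K$ be any sequence. Take Fermi coordinates $(y,z)$ along $\Sigma$ centred at $y_i$, and rescale them by $\varepsilon_i^{-1}$. The rescaled metrics converge smoothly to the Euclidean metric on compact sets, and the distance to $\Sigma$ becomes $|z|$. The rescaled maps $v_i$ have gradient at most $\Lambda$.

A subsequence of $(v_i)$ converges smoothly on compact sets to an entire harmonic map $v$, with $|\nabla v|\leq\Lambda$ and $v\cdot p\geq c$ for $|z|\geq\Lambda$. By Theorem \ref{Main}, $v=v_0(z)$ is rational in $z$ or $\bar z$. This is the first assertion.

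Under the degree hypothesis, $v_0$ has degree $\pm1$, because it omits $-p$ outside $B_\Lambda^2$. It is therefore a diffeomorphism. For large $i$, the map $v_i(0,\cdot)$ is then injective on $\overline{B_\Lambda^2}$, with uniformly invertible differential, and $\nabla_yv_i\to0$ uniformly on $\{0\}\times\overline{B^2_\Lambda}$. Since $v_i\cdot p\geq c$ on the boundary circle and the degree is nonzero, every $q$ with $q\cdot p\leq0$ has exactly one preimage in this disc.

The sequence $(y_i)$ was arbitrary, so these statements hold uniformly over $K$. By the implicit function theorem, $\{u_i=q\}$ is a normal graph over $K$. Its height is at most $\Lambda\varepsilon_i$. Its slope in Fermi coordinates is $-(\nabla_zv_i)^{-1}\nabla_yv_i$, which tends to zero uniformly in $q$. \qed

\section{Rigidity of Yang--Mills connections}\label{Gauge}

In dimension five, the decay needed for Theorem \ref{Abstract} follows from a refined Kato inequality, a special case of \cite{CGH}.

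\begin{lemma}\label{Kato}
Under hypothesis \textup{(1)} of Theorem \ref{YM}, $|F|\leq C|z|^{-21/8}$ for large $|z|$.
\end{lemma}

\begin{proof}
At a point where $F\neq0$, choose an orthonormal basis of $\R^5$ with $e_1$ parallel to $\nabla|F|$. For distinct $b,c\neq1$, the Yang--Mills equation and the Bianchi identity give
\[
\nabla_1F_{1c}=-\sum_{a\neq1,c}\nabla_aF_{ac},\qquad\nabla_1F_{bc}=\nabla_bF_{1c}-\nabla_cF_{1b}.
\]
Each right side has at most three terms. The components which occur there are all different, and none is a component of $\nabla_1F$. Hence
\[
|\nabla F|^2\geq\tfrac43|\nabla_1F|^2\geq\tfrac43\bigl|\nabla|F|\bigr|^2.
\]
The Bochner formula \cite{BL} gives $\frac12\Delta|F|^2\geq|\nabla F|^2-C|F|^3$. It follows that $g=|F|^{2/3}$ satisfies $\Delta g\geq-C|F|g$ on $\{g>0\}$. Put $\rho=|z|$, and choose $R_1$ so that $C|F|\leq\frac14\rho^{-2}$ for $\rho\geq R_1$.

For $\eta>0$, let $\varphi=\rho^{-7/4}+\eta\rho^{-1}$. In $\R^4$ we have $\Delta\rho^{-s}=s(s-2)\rho^{-s-2}$, so $\Delta\varphi\leq-\frac7{16}\rho^{-2}\varphi$. The quotient $h=g/\varphi$ therefore satisfies
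\begin{equation}\label{quotient}
\Delta h+2\nabla\log\varphi\cdot\nabla h\geq\tfrac3{16}\rho^{-2}h\qquad\text{on }\{h>0,\ \rho>R_1\}.
\end{equation}
Put $A_0=1+R_1^{7/4}\sup g$. Then $h\leq A_0$ on $\{\rho=R_1\}$. Since $g=o(\rho^{-4/3})$ uniformly in $y$, there is $R_2=R_2(\eta)$ such that $h\leq A_0$ for $\rho\geq R_2$.

Suppose that $h>A_0$ somewhere in $\{\rho>R_1\}$. For small $\kappa>0$, the function $h-\kappa\sqrt{1+y^2}$ attains its maximum over $\{\rho\geq R_1\}$ at a point where $h>A_0$, and hence $R_1<\rho<R_2$. At that point $\nabla_zh=0$ and $\Delta h\leq\kappa$. Then \eqref{quotient} gives $\frac3{16}R_2^{-2}A_0\leq\kappa$, which is false for small $\kappa$.

Thus $g\leq A_0\varphi$ on $\{\rho\geq R_1\}$. Letting $\eta\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{YM}]
In case (1), Lemma \ref{Kato} shows that $P$ is $\frac34$-confined. In cases (2) and (3) it is $0$-confined. Theorem \ref{Abstract} therefore gives $t\equiv0$ in cases (1) and (2).

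In case (3), we verify \eqref{minimal}. Since $G_2$ acts transitively on associative planes, we may take the defining three-form to be
\[
\phi=dy^{123}-\sum_{i=1}^3dy^i\wedge\omega_i.
\]
Here $\omega_1,\omega_2,\omega_3$ is the standard orthogonal basis of self-dual forms on $\R^4$, with $|\omega_i|^2=2$. The instanton equation says that $F$ is orthogonal to $\iota_v\phi$ for all $v$.

Let $F^\pm$ be the self-dual and anti-self-dual parts of the restriction of $F$ to a fibre $\{y\}\times\R^4$. Taking $v=\partial_{y^1}$ gives $F(\partial_{y^2},\partial_{y^3})=\langle F^+,\omega_1\rangle$, and similarly for the cyclic permutations. Thus
\begin{equation}\label{G2}
\sum_{i<j}|F_{ij}|^2=2|F^+|^2.
\end{equation}
Since $t=\sum_{i,\alpha}|F_{i\alpha}|^2+2\sum_{i<j}|F_{ij}|^2$, we obtain
\[
e-\frac t2=\frac12\Bigl(\sum_{\alpha<\beta}|F_{\alpha\beta}|^2-\sum_{i<j}|F_{ij}|^2\Bigr)=\frac12\bigl(|F^-|^2-|F^+|^2\bigr).
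\]
Hence $\mathbf f(y)=-\frac12\int_{\{y\}\times\R^4}\langle F\wedge F\rangle$. The form $\langle F\wedge F\rangle$ is closed. Apply Stokes' theorem on the product of a segment in $\R^3$ with $B_R^4$. The lateral boundary term is $O(R^{-3})$, so $\mathbf f$ is constant. Thus \eqref{minimal} holds with $E_0=\mathbf f(0)$, and $t\equiv0$. By \eqref{G2}, also $F^+=0$.

In all three cases we have shown that $\iota_{\partial_{y^i}}F=0$ for every $i$. Let $Y=\sum_iy^i\partial_{y^i}$. Parallel transport from $\{0\}\times\R^4$ along the rays in $y$ gives a smooth gauge with $\iota_YA=0$. In this gauge, $\mathcal L_YA=\iota_YF=0$. So $A$ is invariant under the maps $(y,z)\mapsto(sy,z)$ for $s>0$. Letting $s\to0$ shows that $A$ is the pullback of its restriction to $\{0\}\times\R^4$. This restriction is a Yang--Mills connection, and it has finite energy by \eqref{confined}.
\end{proof}

\appendix
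\section{Sources supported in a cylinder}

Let $n=m+2\geq3$, and let $a$ be a measurable function with $0<\lambda\leq a\leq1$. We use the following facts about weak solutions of $\dv(a\nabla h)=0$; see \cite[Chapter 8]{GT}. They satisfy Caccioppoli's inequality and are locally bounded in terms of their $L^2$ norm. For some $\theta\in(0,1)$, they obey
\[
\operatorname{osc}_{B^n_s}h\leq C(s/r)^\theta\sup_{B^n_r}|h|,\qquad s\leq r.
\]
In particular, bounded entire solutions are constant. We also use that the Green function on $\R^n$ is bounded by $C|x-x'|^{-m}$ \cite{LSW}.

\begin{lemma}\label{Linear}
Let $G$ be a vector field which vanishes for $|z|\geq R$ and satisfies $\sup_x\|G\|_{L^2(B_1^n(x))}<\infty$. Suppose that $w\in W^{1,2}_{\mathrm{loc}}\cap L^\infty$ solves $\dv(a\nabla w)=\dv G$ in $\R^n$. Then there is a constant $w_\infty$ such that $|w-w_\infty|\leq C|z|^{-\theta}$ for large $|z|$.
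\end{lemma}

\begin{proof}
For $l\in\mathbb Z^m$, let $G_l$ be the restriction of $G$ to $(l+[0,1)^m)\times\R^2$, and put $x_l=(l,0)$. Then $\|G_l\|_{L^2}\leq C$, and $G_l$ is supported in $B^n_L(x_l)$ for a fixed $L\geq1$. The Lax--Milgram theorem gives a solution $v_l$ of $\dv(a\nabla v_l)=\dv G_l$ with
\begin{equation}\label{energyv}
\|\nabla v_l\|_{L^2}+\|v_l\|_{L^{2n/(n-2)}}\leq C.
\end{equation}

Suppose that $d=|x-x_l|\geq8L$, and let $\psi\in C_c^\infty(B_1^n(x))$. Let $h$ be the Green potential of $\psi$, so that $-\dv(a\nabla h)=\psi$. On $B^n_{d/2}(x_l)$, the function $h$ solves the homogeneous equation and $|h|\leq Cd^{-m}\|\psi\|_{L^1}$. Caccioppoli's inequality and the oscillation estimate give
\[
\|\nabla h\|_{L^2(B^n_L(x_l))}\leq C\operatorname{osc}_{B^n_{2L}(x_l)}h\leq Cd^{-m-\theta}\|\psi\|_{L^1}.
\]
Since $\int v_l\psi=\int a\nabla v_l\cdot\nabla h=\int G_l\cdot\nabla h$, we conclude that
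\begin{equation}\label{pointv}
|v_l(x)|\leq C|x-x_l|^{-m-\theta}\qquad\text{for }|x-x_l|\geq8L.
\end{equation}

The right side is summable over $l\in\mathbb Z^m$. By \eqref{energyv}, \eqref{pointv} and Caccioppoli's inequality, the series $v=\sum_lv_l$ converges in $W^{1,2}_{\mathrm{loc}}$, and $v$ has uniformly bounded $L^2$ norm on unit balls. Moreover, for $|z|\geq8L$,
\[
|v(y,z)|\leq C\sum_l(|z|+|y-l|)^{-m-\theta}\leq C|z|^{-\theta}.
\]
The difference $w-v$ is an entire solution of the homogeneous equation with uniformly bounded $L^2$ norm on unit balls. It is therefore bounded, and hence constant.
\end{proof}

\end{document}
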